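# Extensive space-time chaos in the Navier–Stokes equations with a steady force

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions two and three we construct a smooth, steady, spatially periodic force for which the incompressible Navier–Stokes equations have positive topological entropy per unit volume. There are no walls and no friction. Consequently the Ruelle–Lieb bound on entropy in terms of dissipation is sharp in order of magnitude. The proof uses no computer assistance.

## 1. Introduction

We consider mild solutions of

$$\partial_tu+u\cdot\nabla u+\nabla p=\Delta u+f(x),\qquad \operatorname{div}u=0,\qquad x\in\mathbb R^d,\quad d\in\{2,3\}.\tag{NS}$$

**Previous results.** Ruelle [Ru] raised the question of whether chaos in a viscous fluid is extensive, that is, proportional to the volume. He and Lieb [Li] proved that the entropy of an invariant measure satisfies

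$$h\le C\,\mathbb E\int|\nabla u|^{1+d/2}dx.\tag{1}$$

Extensive lower bounds are known for the dimension of the attractor [Liu, KISZ]. They come from unstable equilibria and give no entropy.

Positive entropy for (NS) on a fixed torus was recently proved by Cadiot [Ca], with computer assistance. Repeating his solutions periodically gives entropy independent of the volume, hence none per unit volume.

Entropy per unit volume was defined by Collet and Eckmann [CE]. Its positivity is known for certain model equations, including a forced Swift–Hohenberg equation [MZ] and a one-dimensional quintic Ginzburg–Landau equation [TZ]. To my knowledge it was open for (NS).

**New results.** Let $Q=[-\frac12,\frac12]^d$.

**Theorem 1.** *Let $d\in\{2,3\}$. There are a smooth, time-independent, $\mathbb Z^d$-periodic, divergence-free force $f$ of mean zero, a time $T>0$, and closed sets $\mathcal K_+,\mathcal K_-\subset L^1(Q)$ at positive distance, with the following property. For every array $b\in\{+,-\}^{\mathbb Z^d\times\mathbb Z}$, (NS) has a solution $u_b$ on $\mathbb R^d\times\mathbb R$ with*

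$$u_b(j+\cdot,kT)|_Q\in\mathcal K_{b_{j,k}}\qquad\text{for all }j,k.$$

*These solutions, and each of their derivatives, are bounded uniformly in $b$. If $b$ is $N\mathbb Z^d$-periodic in $j$, then $u_b$ is $N\mathbb Z^d$-periodic with mean zero.*

Thus the space-time entropy is at least $T^{-1}\log2$. On the torus of side $N$, the same force has a compact invariant set of smooth solutions with entropy at least $N^dT^{-1}\log 2$.

**Corollary 2.** *(a) For $d=2,3$ there are steady forces on the unit torus, and invariant measures of arbitrarily large entropy, for which (1) is reversed with a fixed positive constant.*

*(b) For $d=2$, let $\mathfrak h(\mathrm{Gr})$ be the supremum of the topological entropy of the global attractor on the unit torus, over smooth mean-zero forces with $\|f\|_{H^{-1}}\le \mathrm{Gr}$. Then $c\,\mathrm{Gr}^2\le\mathfrak h(\mathrm{Gr})\le C\,\mathrm{Gr}^2$ for all large $\mathrm{Gr}$.*

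For comparison, rescaling [Ca] gives $\mathfrak h\ge c\,\mathrm{Gr}$.

*Proof.* Rescale the $N$-periodic solutions to $Nu(Nx,N^2t)$. The force $N^3f(Nx)$ has $H^{-1}$ norm $cN^2$, the gradients are $O(N^2)$, and the entropy is at least $cN^{d+2}$. The variational principle gives (a), and the lower bound in (b) follows as well.

The upper bound in (b) is known. It combines the variational principle, the energy inequality $\mathbb E\|\nabla u\|_2^2\le\|f\|_{H^{-1}}^2$, and (1), for which see [Te, Th] in the periodic case. ∎

The force is not explicit, and we do not claim that the chaotic set is attracting.

**Method.** We build a lattice of chaotic cells. Momentum conservation makes their interaction decay like $|x|^{1-d}$, which is not summable. So the cells are not weakly coupled, however far apart they are.

We overcome this with the key idea of Turaev and Zelik [TZ]. They stop the random walk of chaotic solitons by switching between periodic orbits with different mean drifts. Here the quantity that walks is the accumulated stress, a field governed by a forced heat equation. We keep it bounded by switching between periodic orbits with different mean stresses.

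Other ingredients we draw on are the anisotropic kinetic alpha effect [FSS], dilute homogenization [CM], and the realization of vector fields on neutral modes, as in [Va].

## 2. Notation

Let $\mathbb P$ be the Leray projector, $S(w)$ the symmetric gradient, and $\mathbb S$ the space of trace-free symmetric matrices. A *stress* is an $\mathbb S$-valued field. Since $\mathbb P\operatorname{div}$ annihilates scalar matrices, we tacitly replace symmetric tensors by their trace-free parts.

The kernel $K_t$ of $e^{t\Delta}\mathbb P\operatorname{div}$ obeys the Oseen bounds

$$|\nabla^mK_t(x)|\le C_m(|x|^2+t)^{-(d+1+m)/2}.\tag{2}$$

For $\operatorname{Re}\lambda\ge0$ put

$$\mathcal Gh(t)=\int_0^\infty K_s*h(t-s)\,ds,\qquad G_\lambda=\int_0^\infty e^{-\lambda s}K_s\,ds,\qquad G=G_0 .$$

We identify kernels with convolution operators. For $M\in\mathbb S$ one has $G(x)M=-c_d(x\cdot Mx)\,x/|x|^{d+2}$, with $c_d>0$.

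We use the following unique continuation property.

**(UC)** *If $u,p$ are smooth on $\mathbb R^d$, $\operatorname{div}u=0$, the field $F=\Delta u-\nabla p$ satisfies $|F|\le C(|u|+|\nabla u|)$, and $u$ vanishes on a ball, then $u\equiv0$.*

This goes back to Fabre and Lebeau [FL]. To obtain it in this form, apply the Carleman estimates [LW, Lemmas 2.1 and 2.4] to $u$ and to $p$, using $\Delta p=-\operatorname{div}F$. With $l=|\log|x||$ and $d\mu=(|x|l^2)^{-2\beta}|x|^{-d}dx$, they give on a small ball

$$\beta\int l^{-2}(|u|^2+|x|^2|\nabla u|^2)\,d\mu\le C\beta\int l^4|x|^4|F|^2d\mu+\text{cut-off terms}.$$

Absorb the term in $F$ and let $\beta\to\infty$.

## 3. Steady forces realize every linear stress law

For a divergence-free field $W$ put $B_Wv=-(W\otimes v+v\otimes W)$. Call $W\in C_c^\infty$ *weak* if $\sup_x\int|W(y)||x-y|^{1-d}dy<\kappa$, where $\kappa$ is a small absolute constant. For weak $W$ define $\alpha_W\in\operatorname{Hom}(\mathbb R^d,\mathbb S)$ by

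$$\alpha_We=\int B_W(1-GB_W)^{-1}e\,dx .$$

The field $\rho^{-1}W(x/\rho)$ is weak and has tensor $\rho^{d-1}\alpha_W$. The field $-W(-x)$ has tensor $-\alpha_W$.

**Lemma 3.** *The tensors $\alpha_W$ span $\operatorname{Hom}(\mathbb R^d,\mathbb S)$.*

*Proof.* Their span $\mathcal A$ is $O(d)$-invariant. It contains the cubic Taylor coefficient of $s\mapsto\alpha_{sW}$ for every $W$. Regard tensors as bilinear forms $M:\alpha e$.

Polarize the cubic coefficient, and concentrate the three Fourier transforms at non-collinear $k_1,k_2,k_3$ with sum zero and amplitudes $a_i\perp k_i$. It follows that $\mathcal A$ contains the symbol

$$\sum_{\rm cyc}\frac{\beta_2+\beta_3}{|k_1|^2}\,(\mathbb P_{k_1}Ma_1)\cdot\big[(a_2\cdot k_3)a_3+(a_3\cdot k_2)a_2\big],\qquad\beta_i=\frac{e\cdot k_i}{|k_i|^2}.$$

For $k_i$ in the $(x_1,x_2)$-plane and $a_i=k_i^\perp$, this equals

$$(k_2\wedge k_3)\sum_{\rm cyc}|k_1|^{-4}(a_1\cdot Ma_1)(\beta_2+\beta_3)(|k_2|^2-|k_3|^2).$$

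Take $k_1=(-2,0)$ and $k_{2,3}=(1,\pm t)$ with $0<t<1$. Writing $e^i$ for the components of $e$, we get a nonzero multiple of

$$(1-t^2)M_{12}e^1+(t^2M_{11}+M_{22})e^2.\tag{3}$$

Let $d=3$. By linearity in $t^2$ we may put $t=1$, which gives $-M_{33}e^2$. So $\mathcal A$ contains $(a\cdot Ma)(n\cdot e)$ whenever $a\perp n$. Suppose a triple $(M_k)\in\mathbb S^3$ is orthogonal to all these forms. Then the vector $(a\cdot M_ka)_k$ is parallel to $a$ for all $a$, so it equals $(l\cdot a)a$ for some $l$. Taking the Laplacian in $a$ gives $l=0$, and hence $M_k=0$.

Let $d=2$. Identify $\mathbb R^2$ with $\mathbb C$, and $\mathbb S$ with $\mathbb C$ through $M_{11}+iM_{12}$. By (3) and rotation invariance, $\mathcal A$ contains all complex-linear maps. For $W=W_1+W_2(\cdot-x)$ and $|x|\to\infty$,

$$\alpha_W=\alpha_1+\alpha_2+\alpha_2G(x)\alpha_1-\alpha_1G(x)\alpha_2+O(|x|^{-2}),\qquad \alpha_i=\alpha_{W_i}.$$

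By homogeneity and bilinearity, $\mathcal A$ is closed under the bracket $\alpha_2G(x)\alpha_1-\alpha_1G(x)\alpha_2$. For $x=1$, $\alpha_1=1$ and $\alpha_2=i$, the bracket is a nonzero multiple of $e\mapsto\operatorname{Re}(ie)-i\operatorname{Re}e=-i\bar e$. Rotations now give all antilinear maps. ∎

Write $\|V\|_t$ for the $C^{1/4}$ norm on $\mathbb R^d\times(-\infty,t]$.

**Proposition 4.** *Let $\mathbf A$ be a smooth $L\mathbb Z^d$-periodic field with values in $\operatorname{Hom}(\mathbb R^d,\mathbb S)$, and let $\delta'>0$. There are a smooth, periodic, divergence-free $U$ of mean zero, and maps $z[V]$, $E[V]$ on the unit ball of $C^{1/4}(\mathbb R^{d+1})$ commuting with lattice translations, such that:*

1. *$E[0]=0$ and $\|E[V](t)-E[\tilde V](t)\|_\infty\le\delta'\|V-\tilde V\|_t$.*
2. *$|z|\le1$, $\sup_{x,t}\int_{x+LQ}|z|\le\delta'$, and $z$ has mean zero when $V$ is $NL\mathbb Z^d$-periodic.*
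3. *Put $f=-\Delta U+\mathbb P(U\cdot\nabla U)$. Then $U+V+z[V]$ solves (NS) on any time interval on which $V$ is divergence-free and solves*

$$\partial_tV=\Delta V+\mathbb P\operatorname{div}\big(\mathbf AV-V\otimes V+E[V]\big).\tag{4}$$

*Proof.* By Lemma 3, $\mathbf A=\sum_la_l(x)\alpha_{W_l}$, a finite sum with smooth periodic $a_l>0$. In each cube of a grid of mesh $h$ dividing $L$, place one rescaled copy of each $W_l$, at mutual distances at least $ch$. Give the copy of $W_l$ at $x_0$ the size $\rho$ defined by $\rho^{d-1}=a_l(x_0)h^d$. Then $\rho\ll h$. Let $U$ be the sum of all the copies.

Let $\chi_r$ be an even spatial mollifier of radius $r$. We fix a small $r$ and then let $h\to0$. The constants in $O(\cdot)$ depend on neither.

The operator $\mathcal G^r=\mathcal G(1-\chi_r*)$ has, by (2), a kernel whose absolute time integral is at most

$$k_r(x)=C\min(|x|^{1-d},r^2|x|^{-1-d}).$$

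Note that $\int k_r=O(r)$. Each copy has $L^1$ norm $O(h^d)$. In $k_r*|U|(x)$, the copy nearest to $x$ therefore contributes at most $C\kappa$, and all the others together contribute $O(r)+o(1)$. Hence

$$z=\mathcal G^r(B_Uv-v\otimes v),\qquad v=V+z,$$

is solved by contraction in $|z|\le1$. The solution is a causal, uniformly Lipschitz function of $V\in L^\infty$. Property 3 holds with

$$E[V]=\chi_r*(B_Uv-v\otimes v)-(\mathbf AV-V\otimes V).$$

Denote differences for two inputs by a star, divided by $\|V-\tilde V\|_t$. At times up to $t$ we have $|z^*|\le Ck_r*(1+|U|)$. So the averages of $|z^*|$ over balls of radius $r$ are $O(r)$. Taking $\tilde V=0$ gives the same for $z$, and property 2 follows. These bounds also give

$$\chi_r*(v\otimes v)^*=(V\otimes V)^*+O(r^{1/4}).$$

On the support of a copy $W$ of $W_l$ at $x_0$,

$$v^*=V^*(x_0,\cdot)+\mathcal GB_Wv^*+O(r)+o(1).$$

The error comes from the other copies, the quadratic term, the oscillation of $V^*$, and the mollified self-interaction, which is $O(h^dr^{1-d})$.

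By the Neumann series, $e(\cdot)\mapsto\int B_W(1-\mathcal GB_W)^{-1}e\,dx$ is $\rho^{d-1}$ times a convolution in time. The convolving measure is a fixed finite measure of total mass $\alpha_{W_l}$, rescaled to time scale $\rho^2$. Thus

$$\int B_Wv^*dx=a_l(x_0)h^d\big(\alpha_{W_l}V^*(x_0,t)+O(r)+o(1)\big).$$

Summing against $\chi_r$ produces a Riemann sum, so $\chi_r*B_Uv^*=\mathbf AV^*+O(r^{1/4})+o(1)$. This proves property 1. ∎

## 4. A localized neutral mode

Let $J=(x_2^2,x_1^2)$ if $d=2$, and $J=(x_2^2,x_3^2,x_1^2)$ if $d=3$. This field is divergence-free and $\Delta J$ is a gradient.

**Lemma 5.** *Let $u$ be a complex field that is analytic, divergence-free and parallel to $J$ near $0$. If $\operatorname{curl}(\Delta-\lambda)u=0$, then $u=cJ$ with $\lambda c=0$. Moreover, $\operatorname{curl}\Delta u$ is never a nonzero multiple of $\operatorname{curl}J$ or of $\operatorname{curl}(J\cdot\nabla J)$.*

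*Proof.* Let $d=3$. Each homogeneous part of $u$ is $J$ times a polynomial first integral of $J$. By Jouanolou's theorem [Jo], this field has only constant polynomial first integrals. So $u=cJ$. Both claims follow, since $\operatorname{curl}J$ and $\operatorname{curl}(J\cdot\nabla J)$ are nonzero.

Let $d=2$. The polynomial $\psi_0=x_1^3-x_2^3$ is a square-free first integral. Every homogeneous polynomial first integral is therefore a multiple of a power of $\psi_0$, and the stream function of $u$ is $\sum_{k\ge1}c_k\psi_0^k$.

The polynomials $\Delta\psi_0^k$ for $k\ge1$ and $\Delta^2\psi_0^k$ for $k\ge2$ are nonzero, as one sees on $x_2=0$. Their degrees are respectively $1$ and $2$ modulo $3$. This proves the first claim and excludes $\operatorname{curl}J$, which has degree one. Finally, $\Delta^2\psi_0^2=360(x_1^2+x_2^2)-144x_1x_2$ is not proportional to $\operatorname{curl}(J\cdot\nabla J)=2(x_2^2-x_1^2)$. ∎

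Let $A\in C_c^\infty(\mathbb R^d;\operatorname{Hom}(\mathbb R^d,\mathbb S))$. The operators $G_\lambda A$ are compact on continuous fields over any closed ball containing $\operatorname{supp}A$.

The cokernel of $1-GA$ is represented by the *adjoint modes*: stresses $\Theta$ with $\int\Theta:AGh=\int\Theta:h$ for all $h$. An adjoint mode tends to zero at infinity. It has the form $S(w)$, where $\operatorname{div}w=0$ and $\Delta w-\nabla p=A^TS(w)$. A nonzero adjoint mode cannot vanish on a ball, as one sees by subtracting a rigid motion from $w$ and using (UC).

**Proposition 6.** *There are smooth $A$ and $h_0$, supported in a ball $B_0$, such that $\phi=\mathbb P\operatorname{div}h_0$ has the following properties.*

*(a) $|\phi|+|\nabla\phi|=O(|x|^{-7})$, $\phi$ has no zeros outside $B_0$, and $\phi$ spans $\ker(1-GA)$.*

*(b) For a suitably normalized adjoint mode, the functional $\langle h\rangle=\int\Theta:h$ satisfies $\langle h_0\rangle=1$ and $\langle\phi\otimes\phi\rangle=-1$. The vector $q$ defined by $q\cdot e=\langle Ae\rangle$ is nonzero.*

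*(c) Fix a real bounded functional $\ell$ on $C(\bar B_0)$ with $\ell\phi=1$, and put $\hat Au=Au-(\ell u)h_0$. Then $1-G_\lambda\hat A$ is invertible for every $\lambda\in i\mathbb R$.*

*Proof.* **Step 1: prescribing the mode.** Start from $h_0=\partial_1^4\chi\;e_1\otimes e_1$, with $\chi$ a radial bump of integral one. Outside a ball, $\phi$ is a nonzero multiple of $\nabla(r^{-6}\cos6\theta)$ if $d=2$, and of $\nabla(r^{-7}P_6(\cos\theta))$ if $d=3$. It has no zeros there, since the Legendre polynomial has only simple roots, all in $(-1,1)$.

Every compactly supported divergence-free field with zero angular momentum is the divergence of a compactly supported symmetric tensor. By adding such fields and using parametric transversality, we arrange that $\phi=J$ near $0$ and that its other zeros are nondegenerate.

We have $\phi=Gh_1$ with $h_1=-\Delta h_0$. This identity survives adding to $h_1$ a compactly supported symmetric tensor that is scalar or divergence-free. A divergence-free symmetric tensor given near a point can be cut off within that class, by cutting off its Airy or Beltrami potential.

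Near $0$, $\operatorname{div}h_1$ is a gradient. We may therefore arrange that $h_1$ vanishes near $0$ and at every other zero of $\phi$. Hadamard's lemma and a partition of unity then give a smooth $A$, vanishing near $0$, with $A\phi=h_1$.

Let $\mathfrak A$ be the affine space of all such $A$ supported in a fixed large ball $B_0$, with the $C^1$ topology. Its directions include

$$\dot Au=\chi\,(n\cdot u)\,M,\qquad n\cdot\phi=0,\quad\chi\in C_c^\infty(B_0\setminus\{0\}),\tag{5}$$

where $n$ and $M$ are smooth real fields.

**Step 2: properties (a) and (b).** Work in the open subset of $\mathfrak A$ where $\dim\ker(1-GA)$ is minimal. There, every adjoint mode $\Theta$ of $A$ extends to a continuous family $\Theta_s$ of adjoint modes of $A_s=A+s\dot A$. If $u=e+G(Au+h)$ with $e$ constant, then

$$\int\Theta_s:(h+A_se)=s\int\Theta_s:\dot Au.\tag{6}$$

Suppose $\Theta\neq0$, and the left side vanishes for every direction (5) and all small $s$. Then $\int\Theta:\dot Au=0$ for all these directions, so $u$ is parallel to $J$ near $0$. In each application below, $u$ solves near $0$ a Stokes system with polynomial force, so it is analytic there.

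Take $h=0$ and $e=0$. Lemma 5 and (UC) show that the kernel is spanned by $\phi$.

Now suppose that one of $\langle h_0\rangle$, $\langle\phi\otimes\phi\rangle$, $\langle Ae_1\rangle$ vanishes on an open set of $A$. The Fredholm alternative provides $u$ with $(h,e)$ equal to $(h_0,0)$, $(\phi\otimes\phi,0)$ or $(0,e_1)$ respectively. By (6), $u$ is parallel to $J$ near $0$. The first two cases contradict Lemma 5. In the third, Lemma 5 and (UC) give $u=c\phi$, which contradicts $u\to e_1$ at infinity.

So all three numbers are nonzero on a nonempty open set $\mathfrak A'$. At the end of the proof we multiply $(\phi,h_0)$ and $\Theta$ by real constants to get the normalizations in (b).

**Step 3: reduction of (c).** If $u=G\hat Au$, pairing with $A^T\Theta$ gives $\ell u=0$, and hence $u=0$. So (c) holds at $\lambda=0$. For $\lambda\ne0$, the identity $(1-G_\lambda A)\phi=\lambda G_\lambda h_0$ gives

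$$1-G_\lambda\hat A=(1-G_\lambda A)(1+\lambda^{-1}\phi\,\ell).$$

We must therefore remove the eigenvalues in $i(0,\infty)$ of $\mathcal L=\Delta+\mathbb P\operatorname{div}(A\,\cdot)$, acting on divergence-free $L^2$ fields. These eigenvalues are isolated and have finite multiplicity. Locally uniformly in $A\in\mathfrak A'$ they stay away from $0$ and $\infty$, because $G_\lambda\hat A$ is norm-continuous and tends to zero as $|\lambda|\to\infty$.

Within $\mathfrak A'$, first minimize their total algebraic multiplicity. Then maximize the number of distinct ones. Then minimize their total geometric multiplicity. Each step leaves a nonempty open set. Suppose an eigenvalue $\lambda$ remains. Under every small perturbation it stays imaginary, does not split, and has smoothly varying eigenspaces.

For an eigenfunction $v$ and an eigenfunction $w$ of the transposed operator,

$$\dot\lambda\int w\cdot v=-\int S(w):\dot Av .$$

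By Lemma 5 and (UC), $v$ is not parallel to $J$ on any neighborhood of $0$. Also $S(w)$ vanishes on no ball: otherwise $w$ would be constant there, and then everywhere by (UC). So the right side is nonzero for some direction (5).

Hence $\int w\cdot v\neq0$ for all nonzero $v$ and $w$, which forces $\lambda$ to be simple. Normalize $\int w\cdot v=1$. Since $\operatorname{Re}\dot\lambda=0$, we obtain for $A$ and all nearby coefficients

$$\operatorname{Re}\big[(n\cdot v)\,S(w)\big]=0\quad\text{whenever }n\cdot\phi=0,\tag{7}$$

at all points of $B_0$ where $\phi\neq0$.

**Step 4: identity (7) cannot persist.** Choose a small ball $B'$ near $0$, with $0\notin\bar B'$ and $A=0$ near $\bar B'$. Choose it, and a field $n\perp\phi$, so that $\nu=n\cdot v$ and $S(w)$ do not vanish on $B'$. Fix $y\in B'$.

By (7), $i\nu S(w)$ is real. The condition $Mn=0$ has codimension $d\ge2$ in $\mathbb S$. So there is a smooth real field $M$ on $B'$ with $M:S(w)=0$ and $M(y)n(y)\neq0$.

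Use these fields in (5), with $\chi\in C_c^\infty(B')$. This perturbation changes neither $w$ nor $\lambda$. By (7), $n\cdot\dot v/\nu$ is real on $B'$, where

$$(\lambda-\mathcal L)\dot v=\mathbb P\operatorname{div}(\chi\nu M),\qquad\int w\cdot\dot v=0 .$$

Let $\chi\to\delta_y$. The difference $\dot v-G_\lambda(\chi\nu M)$ has source $\mathbb P\operatorname{div}(AG_\lambda(\chi\nu M))$. Since $A$ vanishes near $y$, this difference converges in every $H^m$. Consequently

$$\operatorname{Im}\Big[\frac{\nu(y)}{\nu(x)}\,n(x)\cdot G_\lambda(x-y)M(y)\Big]\tag{8}$$

extends smoothly to $x=y$.

Let $\Phi$ be the fundamental solution of $\lambda-\Delta$, and let $\Psi$ be radial with $\Delta\Psi=\Phi$. Then $G_\lambda M=M\nabla\Phi-\nabla(M:\nabla^2\Psi)$. On the cone $x\cdot Mx=0$ this equals $\varkappa(|x|)Mx$, where

$$\varkappa(r)=\frac{\Phi'}r-2\Big(\frac1r\partial_r\Big)^2\Psi=\begin{cases}-\frac{\lambda}{8\pi}\log r+O(1),&d=2,\\[2pt] \frac{\lambda}{16\pi r}+O(1),&d=3.\end{cases}$$

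Restrict (8) to $x=y+te$ with $e\cdot M(y)e=0$. Since $\operatorname{Im}\lambda\ne0$, it has a singularity $t\log|t|$ or $\operatorname{sign}t$, unless $n(y)\cdot M(y)e=0$. The null vectors of a nonzero trace-free form span $\mathbb R^d$. Thus $M(y)n(y)=0$, a contradiction. ∎

We call a translated and rotated copy of these data a *node*. A node may have unstable eigenvalues.

## 5. A chaotic cell of three nodes

**Static response.** If $r=u+G(\hat Ar+h)$, pairing with $A^T\Theta$ gives

$$\ell r=\langle h\rangle+\langle Au\rangle.\tag{9}$$

For a stress $k\in C_c^\infty(\mathbb R^d\setminus\bar B_0)$, put $\hat k=k+\hat A(1-G\hat A)^{-1}Gk$.

The map $k\mapsto(\langle k\rangle,\int\hat k)$ is onto $\mathbb R\times\mathbb S$. Indeed, $a\langle k\rangle+M:\int\hat k=\int k:(M+\Theta')$, where $\Theta'\to0$ at infinity. If this functional vanishes, then $M=0$. Then $a\Theta=0$ outside $B_0$, so $a=0$.

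**The cell.** Take a unit equilateral triangle $p_1p_2p_3$ with no side orthogonal to $q$. By the formula for $G$, for $i\neq j$ there is $\sigma_{ji}\in\mathbb S$ with

$$q\cdot G(p_l-p_i)\sigma_{ji}=\delta_{lj}\qquad\text{for both }l\ne i.$$

We may assume $\sigma_{21}\ne\sigma_{12}$. For $d=3$ there is enough freedom in the choice. For $d=2$, a common value would be null on two sides meeting at $60^\circ$, and hence zero.

For a $3\times3$ matrix $\mathsf C=(c_{ji})$ and $y\in\mathbb R^3$ put

$$\sigma_i=\sum_{j\ne i}c_{ji}\sigma_{ji},\qquad\sigma(y)=\sum_iy_i\sigma_i,\qquad F(y)=\mathsf Cy+(y_1^2,y_2^2,y_3^2).$$

**Lemma 7.** *For some $\mathsf C$, the equation $y'=F(y)$ has hyperbolic periodic orbits $P_+,P_-$, joined in both directions by transverse heteroclinic orbits, on which the time averages $\sigma_+,\sigma_-$ of $\sigma(y)$ differ.*

*Proof.* We use the following known facts; see [IR, Sh] and [TZ, proof of Lemma 2.3 and Remark 6.6]. For some $E_0$, the equation $x'''=1-x^2+E_0x'$ has a Shilnikov homoclinic loop at $x=-1$. There are hyperbolic periodic orbits that converge to the loop, have periods tending to infinity, and are pairwise joined by transverse heteroclinic orbits.

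The means of $x$ on these orbits tend to $-1$. None equals $-1$, because the mean of $x^2$ is $1$ and $x$ is not constant. So two of the means differ.

For a basis $\pi_1,\pi_2,\pi_3$, define $\mathsf C_0$ by $\pi_3\mapsto\pi_2\mapsto\pi_1\mapsto0$. Let $\vartheta$ be the $\pi_3$-coordinate of the componentwise square of $\pi_1$. For a generic basis, $\vartheta\neq0$. Also $\sigma(\pi_1)\neq0$ generically, with $\sigma$ computed from $\mathsf C_0$. Indeed, $\sigma(\pi_1)$ is rational in the basis, and equals $\sigma_{21}-\sigma_{12}$ for the basis $(1,1,0),(1,0,0),(0,0,1)$.

Write $y=\sum X_i\pi_i$ and take $\mathsf Cy=\mathsf C_0y+(2s^3X_1+E_0s^2X_2)\pi_3$. Substitute $X_i=-\vartheta^{-1}s^{2+i}x_i(st)$. Up to $O(s)$ in $C^1_{\rm loc}$,

$$x_1'=x_2,\qquad x_2'=x_3,\qquad x_3'=2x_1-x_1^2+E_0x_2 .$$

This is the equation above for $x=x_1-1$. The two periodic orbits and their connections persist for small $s$. Since $\sigma(y)=-\vartheta^{-1}s^3(x_1\sigma(\pi_1)+O(s))$, the averages differ. ∎

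Fix this $\mathsf C$. Choose stresses $k_1,k_2,k_3,k_*\in C_c^\infty(\mathbb R^d\setminus\bar B_0)$ with

$$\langle k_i\rangle=0,\qquad\int\hat k_i=\sigma_i,\qquad\langle k_*\rangle=1.$$

Let $B\supset B_0$ be a closed ball containing their supports.

**Lemma 8.** *The operator $\mathcal R=(1-\mathcal G\hat A)^{-1}$ exists on bounded $C(B)$-valued functions of $t\in\mathbb R$. It is the identity plus convolution with a kernel satisfying, for some $\gamma_0>0$,*

$$\int_{\mathbb R}\|\mathcal R(s)\|\,(1+|s|)^{2/5}\max(1,e^{-\gamma_0s})\,ds<\infty .$$

*Proof.* The kernel of $\mathcal G\hat A$ is supported in $s>0$, consists of compact operators, and has norm at most $C\min(s^{-1/2},s^{-3/2})$. So it belongs to this weighted convolution algebra. By Proposition 6(c), continuity and decay in $\lambda$, the symbol $1-G_\lambda\hat A$ is invertible on a strip $0\le\operatorname{Re}\lambda\le\gamma_0$.

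This strip, with a point at infinity, is the maximal ideal space of the scalar algebra with unit. The operator-valued Wiener lemma [BP] now applies. Alternatively, write the kernel as a small kernel plus a finite matrix of scalar kernels, invert the small part, and apply Gelfand's theorem to the resulting determinant. ∎

## 6. Following prescribed itineraries

Let $\Lambda$ be the compact hyperbolic set formed by $P_\pm$ and the two connections. Fix $\zeta_0\in P_+$.

A *$\delta$-path* is a $C^2$ curve $\zeta:[0,\infty)\to\mathbb R^3$ that starts at $\zeta_0$, stays within $\delta$ of $\Lambda$, and has defect $e=\zeta'-F(\zeta)$ with $|e|+|e'|\le\delta$. A path running along one periodic orbit can, from any moment on, switch to the other within a time depending only on $\delta$.

Put $C_0=1+\max_\Lambda(|y|+|F(y)|)$. Let $\mathcal Y$ be the set of countable families $Y=(y_c)$ of Lipschitz curves on $[0,\infty)$ with $|y_c|,|y_c'|\le C_0$. Put

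$$\|Y\|_\gamma=\sup_{c,t}e^{-\gamma t}(|y_c|+|y_c'|).$$

The next lemma adapts [TZ, §§4–5] to couplings that are nonlocal in time.

**Lemma 9.** *There are $\gamma,C>0$ such that the following holds for all small $\delta$. Suppose functionals $R_c$ on $\mathcal Y$ satisfy*

$$|R_c[Y](t)|\le\delta,\qquad |R_c[Y](t)-R_c[\tilde Y](t)|\le\delta e^{\gamma t}\|Y-\tilde Y\|_\gamma.$$

*Then every family of $\delta$-paths $\zeta_c$ determines a solution of $y_c'=F(y_c)+R_c[Y]$ and phases $\theta_c$ with*

$$\theta_c(0)=0,\qquad|\theta_c'-1|+|y_c-\zeta_c(\theta_c)|\le C\delta.$$

*If each $\zeta_c$ is changed only after $\theta_c(t_*)$, then $Y$ and $(\theta_c)$ change by at most $Ce^{-\gamma t_*}$ in $\|\cdot\|_\gamma$.*

*Proof.* On $\Lambda$, let $\beta$ be the covector that annihilates $E^s\oplus E^u$ and has $\beta F=1$. Put $\mathsf B=DF-F\beta$. Along orbits in $\Lambda$, the equation $\xi'=\mathsf B\xi$ agrees with the variational equation on $E^s\oplus E^u$, and it has the solution $e^{-t}F$. So it has a uniform exponential dichotomy.

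By roughness of dichotomies, this persists when $\beta$ is replaced by a nearby smooth field, and the orbit by a curve $x(t)$ near $\Lambda$ with $|x'-F(x)|$ small. Fix $\gamma>0$ below the dichotomy rate. The problem

$$\xi'=\mathsf B(x)\xi+h,\qquad\xi(0)\in E^u(\zeta_0),$$

then has a solution operator that is uniformly bounded in both the unweighted and the weighted norms.

Put $x=\zeta(\theta)$, $y=x+\xi$ and $\theta'=1+\beta(x)\xi$. The equation for each $c$ becomes

$$\xi'-\mathsf B(x)\xi=\big[F(x+\xi)-F(x)-DF(x)\xi\big]-e(\theta)(1+\beta(x)\xi)+R[Y].$$

Given a family $(\xi_c)$ with $|\xi_c|+|\xi_c'|\le C_1\delta$, compute $\theta$, $x$ and the right side, and solve the linear problem. For $C_1$ large and $\delta$ small, this maps the set of such families to itself.

Since $|(\theta-\tilde\theta)'|\le C\delta|\theta-\tilde\theta|+C|\xi-\tilde\xi|$, the phases and $Y$ are Lipschitz in $\xi$ for $\|\cdot\|_\gamma$. The right side has Lipschitz constant $O(\delta)$, and so does the term produced by varying $\mathsf B(x)$. Hence the map is a contraction.

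Finally, apply the maps for the old and the new paths to the old fixed point. Their coefficients, and the arguments of $R$, are bounded and coincide on $[0,t_*]$. So their outputs, and hence their fixed points, differ by at most $Ce^{-\gamma t_*}$. The bound for the phases follows from their equation. ∎

## 7. The lattice

Let $\Gamma$ be the group of rotations by multiples of $2\pi/3$ if $d=2$, and the icosahedral rotation group if $d=3$. It acts irreducibly and nontrivially on $\mathbb S$. So the orbit of a nonzero tensor spans $\mathbb S$ and sums to zero.

For a large parameter $D$ put

$$\varepsilon=D^{-6},\qquad\eta=\varepsilon D^{d-1},\qquad L=D^4.$$

From now on, $o(1)$ refers to $D\to\infty$.

A *cell* consists of three nodes at $Dp_1,Dp_2,Dp_3$. A *cluster* consists of one copy of the cell rotated by $g$ for each $g\in\Gamma$, at mutual distances of order $D^2$. Place identical clusters at the points of $L\mathbb Z^d$. A subscript $n$ denotes data transported to node $n$. For a node of type $i$, $k_n$ is the transported $k_i$, and

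$$\dot A_nu=\frac{\phi_n\cdot u}{|\phi_n|^2}\,(\eta k_n+\varepsilon c_{ii}k_{*,n}).$$

Apply Proposition 4 to $\mathbf A=\sum_n(A_n+\dot A_n)$, with $\delta'=\varepsilon^3L^{-d-1}$. This defines the force.

**The ansatz.** Take $Y\in\mathcal Y$, indexed by cells, with one scalar component $y_n$ per node. Extend it as a constant to negative times. Put

$$a_n(t)=\varepsilon y_n(\varepsilon t),\qquad V_0=\sum_na_n\phi_n,\qquad V=V_0+r .$$

Recall that $\phi=\mathbb P\operatorname{div}h_0$ and $-\Delta\phi=\mathbb P\operatorname{div}(A\phi)$. Hence $V$ solves (4) provided that

$$a_n'=\ell_nr,\qquad\partial_tr-\Delta r=\mathbb P\operatorname{div}\Sigma,\tag{10}$$

$$\Sigma=\sum_n\big[\hat A_nr+\dot A_nV+A_n(V_0-a_n\phi_n)\big]-V\otimes V+E[V].\tag{11}$$

Define the *accumulated stress* by

$$Z(t)=\int_0^te^{(t-s)\Delta}\Sigma(s)\,ds\quad(t\ge0),\qquad Z(t)=0\quad(t<0).$$

Let $\Pi$ be the radial retraction onto the ball of radius $D\eta\varepsilon L^2$ in the norm $\sup_x\int_{x+LQ}|\cdot|$. Given $\Sigma$, set $r=\mathcal G_L\Sigma+H$, where

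$$\mathcal G_L\Sigma(t)=\frac1{L^2}\int_{L^2}^{2L^2}\!\!\int_0^sK_{s'}*\Sigma(t-s')\,ds'ds,\qquad H(t)=\frac1{L^2}\int_{L^2}^{2L^2}K_s*\Pi Z(t-s)\,ds .$$

If $\Pi Z=Z$ at all times, then $r=\mathbb P\operatorname{div}Z$ for $t\ge2L^2$, and the second equation in (10) holds there. Section 8 will arrange this.

**Norms.** Let $\varrho(x)$ be one plus the distance to the nearest node. Put

$$\omega=\varrho^{-d-1}+\varrho^{-d}/\log L,$$

so that $\int_{LQ}\omega\le C$. Measure stresses by $\sup_x|\cdot|/\omega$, and velocities by $\sup_x|\cdot|$. Let $\|\cdot\|$ be the supremum of this over time. Let $\|\cdot\|_w$ be the supremum after division by $w(t)=\max(1,e^{\gamma\varepsilon t})$.

For a quantity $X$ depending on $(Y,\Sigma)$, write $X=\mathbf O(a)$ if both

$$\|X\|\le Ca\quad\text{and}\quad\|X-\tilde X\|_w\le Ca\big(\|Y-\tilde Y\|_\gamma+\|\Sigma-\tilde\Sigma\|_w/(\eta\varepsilon)\big).$$

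Define $\mathbf o(a)$ in the same way. Products obey the usual rules. Causal convolutions with integrable kernels preserve these bounds. So does $\mathcal R$, because $\gamma\varepsilon\le\gamma_0$.

**Proposition 10.** *For large $D$ and every $Y\in\mathcal Y$, equation (11) has a unique solution in a ball $\|\Sigma\|\le C\eta\varepsilon$. It satisfies*

$$\Sigma=\eta\varepsilon\sum_ny_n(\varepsilon t)\hat k_n+\mathbf o(\eta\varepsilon).\tag{12}$$

*If $n$ is the node of type $i$ in cell $c$, then*

$$\ell_nr=\varepsilon^2F_i(y_c(\varepsilon t))+\mathbf o(\varepsilon^2).\tag{13}$$

*Proof.* **Kernel bounds.** By (2), the absolute time integral of the kernel of $\mathcal G_L$ is at most $C|x|^{1-d}(1+|x|/L)^{-2}$. Split the convolution with $\omega$ into distances below $\varrho(x)/2$, distances up to $CL$, and the remaining period boxes. This gives

$$|\mathcal G_L\Sigma|\le C\varrho^{1-d}\|\Sigma\|.$$

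Let $\Omega_n$ be the ball of radius $D/3$ about node $n$. The same estimates give, on $B_n$,

$$|\mathcal G_L(1_{\Omega_n^c}\Sigma)|\le CD^{1-d}\|\Sigma\|,\qquad|(\mathcal G-\mathcal G_L)(1_{\Omega_n}\Sigma)|\le CL^{1-d}\|\Sigma\|.\tag{14}$$

The map $\Pi$ is 2-Lipschitz, and $\int_0^tw\le w(t)/(\gamma\varepsilon)\le L^2w(t)$. So (2) gives

$$H=\mathbf O(D\eta\varepsilon L^{1-d})=\mathbf o(\varepsilon^2).$$

The derivative bounds in (2) also give $V=\mathbf O(\varepsilon)$ in the Hölder norms $\|\cdot\|_t$. Hence $E[V]$ is defined and is $\mathbf o(\varepsilon^2)$.

**Solving (11).** Write (11) as $(1-\mathcal T)\Sigma=\Sigma_0+\Sigma_1$, where

$$\mathcal T=\sum_n\hat A_n\mathcal G_L,\qquad\Sigma_0=\sum_n(a_n\dot A_n\phi_n-a_n^2\phi_n\otimes\phi_n).$$

Apart from $E[V]$ and $\sum\hat A_nH$, the remainder $\Sigma_1$ consists of the following terms.

| Term | Size |
|---|---|
| $\sum A_n(V_0-a_n\phi_n)$ | $\mathbf O(\varepsilon D^{-7})$ |
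| $\sum\dot A_n(V-a_n\phi_n)$ | $\mathbf O(\eta^2\varepsilon)$ |
| $\sum_{m\ne n}a_ma_n\phi_m\otimes\phi_n$ | $\mathbf O(\varepsilon^2D^{-7})$ |
| $V_0\otimes r+r\otimes V_0$ | $\mathbf O(\eta\varepsilon^2)$ |
| $r\otimes r$ | $\mathbf O(D^2\eta^2\varepsilon^2\log L)$ |

The last line uses $|r|\le CD\eta\varepsilon\varrho^{1-d}$. Since $\eta\le D^{-4}$, we have $\Sigma_1=\mathbf o(\varepsilon^2)$.

By (14), $\mathcal T$ differs from $\mathcal T_0=\sum_n\hat A_n\mathcal G1_{\Omega_n}$ by $O(D^{1-d})$ in both operator norms. By Lemma 8, the inverse

$$(1-\mathcal T_0)^{-1}=1+\sum_n\hat A_n\mathcal R_n\mathcal G1_{\Omega_n}$$

is uniformly bounded in both. So $\Sigma\mapsto(1-\mathcal T)^{-1}(\Sigma_0+\Sigma_1)$ preserves a ball $\|\Sigma\|\le C\eta\varepsilon$ and contracts it for $\|\cdot\|_w$. The ball is complete in this metric.

**Slow inputs.** We have

$$|y_n(\varepsilon(t-s))-y_n(\varepsilon t)|\le C(\varepsilon|s|)^{2/5}.$$

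For the difference of two families, the same bound holds with the extra factor $\|Y-\tilde Y\|_\gamma\max(w(t),w(t-s))$. By Lemma 8 and (2), for fixed $h\in L^1\cap L^\infty$ and constant $e$, on $B$,

$$\mathcal R\big[\mathcal G(y_nh)+y_ne\big]=y_n(1-G\hat A)^{-1}(Gh+e)+\mathbf O(\varepsilon^{2/5}).\tag{15}$$

Here $y_n$ is evaluated at $\varepsilon t$. The same holds with $y_n^2$ in place of $y_n$. Since $\Sigma_0=\eta\sum a_nk_n+\mathbf O(\varepsilon^2)$, this proves (12).

**The equation at a node.** By (11) and (14), on $B_n$,

$$r=\mathcal G\hat A_nr+\mathcal G(a_n\dot A_n\phi_n-a_n^2\phi_n\otimes\phi_n)+\mathcal G_L(1_{\Omega_n^c}\Sigma)+\mathbf o(\varepsilon^2).$$

Insert (12) into the third term. By (14), the error in (12) contributes $\mathbf o(\eta\varepsilon D^{1-d})=\mathbf o(\varepsilon^2)$. Nodes outside the cell contribute $\mathbf O(\eta\varepsilon D^{2-2d})=\mathbf o(\varepsilon^2)$.

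For the other two nodes of the cell, $|x|$ is of order $D$, and

$$\int_0^\infty|K_s(x)|(\varepsilon s)^{2/5}ds\le CD^{1-d}(\varepsilon D^2)^{2/5}=o(D^{1-d}).$$

In the frame of the cell, they therefore contribute

$$\varepsilon^2\sum_{l\neq i}y_l\,G(p_i-p_l)\sigma_l+\mathbf o(\varepsilon^2).$$

Apply $\ell_n\mathcal R_n$, and use (15) and (9). The largest error from (15) is $\eta\varepsilon^{7/5}=\varepsilon^2D^{d-17/5}=o(\varepsilon^2)$. The main term is

$$\eta\varepsilon y_i\langle k_i\rangle+\varepsilon^2\Big(c_{ii}y_i\langle k_*\rangle-y_i^2\langle\phi\otimes\phi\rangle+\sum_{l\ne i}y_l\,q\cdot G(p_i-p_l)\sigma_l\Big)=\varepsilon^2F_i(y).$$

This proves (13). ∎

By (13), the equations $a_n'=\ell_nr$, written in the slow time $\varepsilon t$, satisfy the hypotheses of Lemma 9 for any fixed $\delta$ once $D$ is large.

## 8. Arresting the drift: proof of Theorem 1

It remains to choose paths that record the array $b$ and keep $\Pi Z=Z$. Use the time $s=t/L^2$, so that the slow time is $D^2s$. Put

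$$\bar Z(x,s)=\frac{L^{d-2}}{\eta\varepsilon}Z(Lx,L^2s),\qquad|\bar Z|_*=\sup_x\int_{x+Q}|\bar Z| .$$

We need $|\bar Z(s)|_*\le D$ for all $s$.

We choose $T\ge4$ large, then $\delta$ small, then $D$ large. Call a quantity *small* if, for fixed $T$, it tends to zero as $D\to\infty$ and then $\delta\to0$, uniformly in all other choices.

Let $\mathsf p_s$ be the heat kernel. After rescaling, each cluster has diameter $O(D^{-2})$. By (12), for $s_0\le s\le s_0+T$ and in the norm $|\cdot|_*$,

$$\bar Z(s)=e^{(s-s_0)\Delta}\bar Z(s_0)+\sum_{j\in\mathbb Z^d}\int_{s_0}^s\mathsf p_{s-s'}(\cdot-j)\,\mu_j(s')\,ds'+o(1).\tag{16}$$

Here $\mu_j=\sum_{g\in\Gamma}g\cdot\sigma(y_{j,g})$ is the stress of cluster $j$, and $|\mu_j|\le C$.

A cluster can operate in two ways.

* **Idle.** All its cells follow the same orbit, either $P_+$ or $P_-$. Since $\sum_gg\cdot\sigma_\pm=0$, the integral of $\mu_j$ over any idle interval of length at most $T$ is small. The choice of orbit stores one sign.
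* **Active.** During one unit of time, cell $g$ follows $P_+$ for a time $t_g\in[0,1]$, and then follows $P_-$. Up to a small error, $\int\mu_j=\sum_gt_g\,g\cdot(\sigma_+-\sigma_-)$. This linear function of $(t_g)$ is onto $\mathbb S$ and vanishes at $t_g\equiv\frac12$. So its values cover a ball about $0$ of some fixed radius $r_0>0$.

Let $b_{j,k}$ be given for $k\ge1$. We construct paths inductively. The corresponding solutions $Y^k$ from Lemma 9 will satisfy $|\bar Z^k(kT)|_*\le r_0$, with all clusters idle from time $kT$ on. For $k=0$, all paths follow $P_+$ and $\bar Z^0(0)=0$.

**The inductive step.** Given $Y^k$, put $m_j=\int_{j+Q}\bar Z^k(kT)$. Then $|m_j|\le r_0$. Keep every path up to the phase that $Y^k$ reaches at $s=kT+1$. Continue cluster $j$ with an active period producing $-m_j$, and then let it idle on $P_{b_{j,k+1}}$ forever. Let $Y^{k+1}$ be the resulting solution.

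Lemma 9 and the Lipschitz part of (12) give, for $s\le kT+1$,

$$|Y^{k+1}-Y^k|+|\theta^{k+1}-\theta^k|+|\bar Z^{k+1}-\bar Z^k|_*\le Ce^{-\gamma D^2(kT+1-s)}.\tag{17}$$

In particular, the value of $\bar Z$ used to compute $m_j$ changes only by $o(1)$. Each switch takes $s$-time $o(1)$, and the phase speeds are $1+O(\delta)$. So $Y^{k+1}$ follows the intended schedule on $[kT,(k+1)T]$ with small timing errors.

Apply (16) on this interval. The idle periods contribute a small amount. To see this, bound the contribution of lags $s-s'\le s_1$ by $Cs_1$. On the remaining lags, integrate by parts in $s'$, using that the primitive of $\mu_j$ is small. Then let $s_1\to0$.

In each box, the mass of the initial datum and that of the active source cancel, up to a small error. For $x'\in j+Q$ and $1\le s'\le2$,

$$|\mathsf p_T(x-x')-\mathsf p_T(x-j)|+|\mathsf p_{T-s'}(x-j)-\mathsf p_T(x-j)|\le CT^{-1/2}\mathsf p_{2T}(x-j).$$

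Summing over $j$ gives

$$|\bar Z^{k+1}((k+1)T)|_*\le CT^{-1/2}(1+r_0)+\text{small},$$

with $C$ independent of $T,\delta,D$. With our order of choices, the right side is at most $r_0$. This closes the induction. By (16), $|\bar Z^{k+1}|_*\le CT$ on the whole interval.

**Passing to the limit.** By Lemma 9, $Y^k$ converges in $\|\cdot\|_\gamma$ to a solution $Y$ of $a_n'=\ell_nr$. By (17), all later modifications together change $Y^k$ and $\bar Z^k$ on $[0,kT]$ by $o(1)$. Hence

$$\sup_s|\bar Z(s)|_*\le CT+1<D .$$

The retraction is therefore never active, and $V$ solves (4) for $t\ge2L^2$. By Proposition 4, $u=U+V+z[V]$ solves (NS) there, with a bound independent of $b$.

**Reading the signs.** At time $kTL^2$, the cells of cluster $j$ are within $C\delta+o(1)$ of $P_{b_{j,k}}$. Also

$$u=U+\varepsilon y_n\phi_n+o(\varepsilon)\quad\text{in }L^1(B_n).$$

On the three balls of one cell, the two sets of fields $U+\varepsilon y_n\phi_n$, with $y\in P_+$ and with $y\in P_-$, are at $L^1$ distance at least $c\varepsilon$. Let $\mathcal K_\pm$ consist of the fields on $LQ$ whose restrictions to these balls lie within $c\varepsilon/3$ of the respective set. These sets are closed, lie at positive distance, and record the signs $b_{j,k}$.

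All fixed points above are unique, and we use the same switching rule in every cluster. So the construction commutes with lattice translations. Periodic arrays give periodic solutions, and these have mean zero because $U$, $V$ and $z$ do.

**Two-sided arrays.** Apply the construction to the shifts $(b_{j,k-m})_{k\ge1}$, translate time by $mTL^2$, and let $m\to\infty$. Parabolic smoothing bounds all derivatives uniformly. A subsequence therefore converges locally to a mild solution on $\mathbb R^d\times\mathbb R$ with the required signs. The rescaling $u\mapsto Lu(Lx,L^2t)$ makes the force $\mathbb Z^d$-periodic and completes the proof. ∎
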